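\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[A duality principle for group actions]{A duality principle for group actions: amenability and prescribed fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The existence problem in the duality principle for groups is a question about fundamental groups of $\mathrm{II}_1$ factors. We study it for Gabor systems over measure preserving actions, where the dividing line turns out to be amenability. The main theorem determines, for every countable nonamenable group $G$, the countable groups that occur as fundamental groups of orbit equivalence relations of free ergodic actions of $G$. They are exactly the countable groups of compression constants of stable orbit equivalences between such actions, and each is realized by an action whose crossed product has the same fundamental group. In particular, every nonamenable group has a free ergodic action whose crossed product has trivial fundamental group, as Popa and Vaes conjectured in 2008. Also, the fundamental groups arising from actions of the Kazhdan group $\Z^n\rtimes SL(n,\Z)$, $n\geq3$, are exactly the countable subgroups of $\R_+$.
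\end{abstract}
\maketitle

\section{Introduction}

This paper is about the existence problem in the duality principle for frames, and it has two aims. The first is to show that a countable group is amenable exactly when duality is available for Gabor systems over all of its free ergodic actions. The second, on which the first rests, is to prescribe the fundamental group of an action of an arbitrary nonamenable group. This proves a conjecture of Popa and Vaes.

A sequence $\{x_n\}$ in a Hilbert space $\cH$ is a {\it Bessel sequence} if its synthesis operator $c\mapsto\sum c_nx_n$ is bounded from $\ell^2$ to $\cH$. It is a {\it frame} if this operator is also surjective, and a {\it Riesz sequence} if this operator is also bounded below. The duality principle of Gabor analysis \cite{DLL,Jan,RS} says that the time-frequency shifts of a window along a lattice form a frame if and only if its shifts along the adjoint lattice form a Riesz sequence.

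Dutkay, Han and Larson \cite{DHL} extended this principle to dual pairs of projective representations of countable groups. Balan, Dutkay, Han, Larson and Luef \cite{BDHLL} extended it further to multi-frames and super-frames, and singled out the existence of dual pairs as a central problem. That problem is governed by the {\it fundamental group} of a $\mathrm{II}_1$ factor $(M,\tau)$,
$$
\cF(M)=\{\tau(p)/\tau(q):\ p,q\in M\text{ nonzero projections},\ pMp\cong qMq\}\subset\R_+ .
$$

\begin{theo}[\cite{DHL}]\label{thm-DHL}
Let $G$ be a group with infinite conjugacy classes (ICC). A subrepresentation of the regular representation of dimension $t\in(0,1]$ forms a dual pair with a unitary representation of $G$ if and only if $t\in\cF(L(G))$.
\end{theo}

Thus duals always exist for amenable ICC groups \cite{Co76}, and for $\Z^2\rtimes SL(2,\Z)$ they exist only when $t=1$ \cite{Po06a}. The case of free groups, emphasized in \cite{DHL,BDHLL}, has been settled by the isomorphism of the free group factors \cite{OAI}: duals always exist. By \cite{Sh} the same is then true for closed orientable surface groups of genus at least two. So for a group taken by itself, amenability is not the dividing line. We show that it becomes the dividing line when the group is allowed to act, as it does in Gabor analysis.

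Throughout, $G$ is a countably infinite group, and an {\it action} is an essentially free, measure preserving action of $G$ on a standard probability space $(X,\mu)$. We write $\cR_X$ for its orbit equivalence relation and $M_X=L^\infty(X)\rtimes G$ for its crossed product, with canonical unitaries $u_g$. Identify $X$ with $[0,1)$ and put $e_k(x)=e^{2\pi ikx}$. A {\it covariant representation} $\pi$ consists of a normal unital representation $\rho$ of $L^\infty(X)$ and a unitary representation $u$ of $G$ with $u(g)\rho(f)u(g)^*=\rho(f\circ g^{-1})$. The {\it Gabor system} of a vector $\xi$ is
$$
\pi(k,g)\xi=\rho(e_k)u(g)\xi,\qquad k\in\Z,\ g\in G .
$$
Classical Gabor systems with irrational density come from $G=\Z$ acting by a rotation. We call $\xi$ a Bessel, frame or Riesz vector according to the properties of its Gabor system, and we call $\pi$ a {\it frame representation} if it has a frame vector. For an ergodic action, a frame representation is an $M_X$-module and has a dimension $t\in(0,1]$ (Lemma \ref{lem-frame}). Let $W^*(\pi)$ be the von Neumann algebra generated by $\pi$. The next definition is the analogue of the one in \cite{BDHLL}.

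\begin{defi}
A {\it dual} of a frame representation $\pi$ is a covariant representation $\sigma$ of the same action, on the same Hilbert space, such that $W^*(\sigma)=W^*(\pi)'$, the two representations have the same Bessel vectors, and $\sigma$ has a Riesz vector.
\end{defi}

When a dual exists, the frame vectors of $\pi$ are precisely the Riesz vectors of $\sigma$ (Lemma \ref{lem-dual}). Our first result is the following.

\begin{theo}\label{thm-amen}
The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $G$ is amenable.
\item Every frame representation of every ergodic action of $G$ has a dual.
\item Every ergodic action of $G$ has a frame representation of dimension less than one that has a dual.
\end{enumerate}
\end{theo}

This is a consequence of a much more precise statement about fundamental groups.

\begin{defi}
Let $I(G)$ be the set of all ratios $\mu'(E')/\mu(E)$, where $(X,\mu)$ and $(X',\mu')$ are ergodic actions of $G$, and $E\subset X$, $E'\subset X'$ are non-null sets with $\cR_X|_E\cong\cR_{X'}|_{E'}$. The {\it fundamental group} $\cF(\cR_X)$ consists of the ratios obtained with $X'=X$.
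\end{defi}

The set $I(G)$ is the index set of measure equivalences of $G$ with itself, see \cite{Ga05}. We always have $\cF(\cR_X)\subset I(G)$ and $\cF(\cR_X)\subset\cF(M_X)$, and the second inclusion can be strict (see \cite{KS}).

\begin{theo}\label{thm-main}
Let $G$ be any countable nonamenable group and let $H$ be a countable subgroup of $\R_+$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $H\subset I(G)$.
\item There is an ergodic action $X$ of $G$ with $\cF(\cR_X)=H$.
\item There is an ergodic action $X$ of $G$ with $\cF(\cR_X)=\cF(M_X)=H$.
\end{enumerate}
\end{theo}

The case $H=\{1\}$ was conjectured by Popa and Vaes \cite[end of Section 1]{PVb}, who pointed out that it would give a new characterization of amenability.

\begin{coro}\label{coro-PV}
Every countable nonamenable group has a free ergodic probability measure preserving action whose crossed product and orbit equivalence relation both have trivial fundamental group.
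\end{coro}

In \cite[Theorem 1.3]{PVb}, every subgroup of $\mathbb Q_+$ generated by primes is realized by an action of $\Z^n\rtimes SL(n,\Z)$, $n\geq3$. Popa and Vaes expected that all subgroups of $\mathbb Q_+$ occur for this group. They also asked whether actions of an ICC property (T) group can produce irrational numbers, and whether the union of the resulting fundamental groups must be countable. The next corollary settles these three points. Its proof uses the scaling of lattices that underlies Gabor duality.

\begin{coro}\label{coro-T}
Let $G=\Z^n\rtimes SL(n,\Z)$ with $n\geq3$. As $X$ ranges over the ergodic actions of $G$, both $\cF(M_X)$ and $\cF(\cR_X)$ range over exactly the countable subgroups of $\R_+$.
\end{coro}

Earlier realization theorems depend on special structure of the acting group. Trivial fundamental groups were obtained from relative property (T) or from $\ell^2$-Betti numbers \cite{Ga02,Po06a,Po06b}. All countable subgroups, and many uncountable ones, were realized for infinite free products \cite{PVa,PVb}; see also the explicit constructions in \cite{Dep}. Property (T) factors whose fundamental group contains a given rational number were found very recently \cite{T}. Theorem \ref{thm-main} assumes nothing beyond nonamenability.

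We briefly describe the proof and its sources. The theorem of Gaboriau and Lyons \cite{GL}, in the form given by Bowen, Hoff and Ioana \cite{BHI}, places an action of a free group inside the orbits of $G$. Epstein's co-induction \cite{Ep} then labels the points of each orbit by points of $\T^2$. By relative property (T) and separability there are only countably many such labelings. This type of argument goes back to \cite{Co80,Po06a,GP,Io}, and by itself it only makes the fundamental group countable.

The new step is to tell the original labeling apart from all the others. We attach random signs to it, twisted by a generic function of the label. Hypercontractivity shows that the signs create no new labelings, and genericity shows that no other labeling carries such signs. The size of the original labeling thus becomes an invariant. The passage from the equivalence relation to the factor follows Popa's method for Bernoulli actions \cite{Po06b}.

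\section{Proof of Theorem \ref{thm-amen}}

In this section we deduce Theorem \ref{thm-amen} from Corollary \ref{coro-PV}. Fix an ergodic action and put $M=M_X$. The two lemmas below adapt arguments of \cite{DHL}.

\begin{lem}\label{lem-frame}
The frame representations are, up to unitary equivalence, the left modules $L^2(M)p$, where $p\in M$ is a nonzero projection. A covariant representation with a Riesz vector contains $L^2(M)$.
\end{lem}

\begin{proof}
The elements $e_ku_g$ form an orthonormal basis of $L^2(M)$. So the synthesis operator of a Bessel vector $\xi$ can be viewed as the operator $T:L^2(M)\to\cH$ with $T(e_ku_g)=\pi(k,g)\xi$. Approximating $f\in L^\infty(X)$ by its Fej\'er means and using normality of $\rho$, we get $T(fu_g)=\rho(f)u(g)\xi$. Hence $T$ is an intertwiner. Both assertions follow from its polar decomposition, and from the fact that $p$ is a frame vector for $L^2(M)p$.
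\end{proof}

The {\it dimension} of $L^2(M)p$ is $\tau(p)$.

\begin{lem}\label{lem-dual}
A frame representation $\pi$ of dimension $t$ has a dual if and only if $t\in\cF(M)$. If $\sigma$ is a dual, then the frame vectors of $\pi$ are the Riesz vectors of $\sigma$.
\end{lem}

\begin{proof}
Let $\pi$ act on $L^2(M)p$. Its commutant is the right action of $pMp$. If $\sigma$ is a dual, then $W^*(\sigma)$ is a factor, so restriction to the copy of $L^2(M)$ given by Lemma \ref{lem-frame} identifies it with $M$. Therefore
\begin{equation}\label{eq-sigma}
\sigma(k,g)\xi=\xi\,\Psi(e_ku_g)
\end{equation}
for an anti-isomorphism $\Psi:M\to pMp$. The map $fu_g\mapsto u_g^*f$ extends to an anti-automorphism of $M$, so such a $\Psi$ exists if and only if $t\in\cF(M)$.

Conversely, given $\Psi$, define $\sigma$ by (\ref{eq-sigma}). Up to a scalar and a unitary, the synthesis operators of $\xi$ for $\pi$ and $\sigma$ are $x\mapsto x\xi$ on $L^2(M)$ and $y\mapsto\xi y$ on $L^2(pMp)$. Each is bounded exactly when $\xi\in Mp$. In that case the first is surjective, and the second is bounded below, exactly when $\xi^*\xi$ is invertible in $pMp$. This holds for $\xi=p$, so $\sigma$ is a dual, and the last assertion follows as well.
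\end{proof}

Replacing $\xi^*\xi$ by $\sum_i\xi_i^*\xi_i$, or by the matrix $(\xi_i^*\xi_j)$, gives in the same way the duality between multi-frames and super-frames of \cite{BDHLL} for $(\pi,\sigma)$.

\medskip
\noindent{\bf Proof of Theorem \ref{thm-amen}.}
If $G$ is amenable, then $M_X$ is the hyperfinite $\mathrm{II}_1$ factor \cite{Co76}, whose fundamental group is $\R_+$. So (i) implies (ii) by Lemma \ref{lem-dual}, and (ii) clearly implies (iii). If $G$ is not amenable, then the action given by Corollary \ref{coro-PV} violates (iii). \qed

\section{Proof of Theorem \ref{thm-main}}

We divide the proof into two theorems, one for the equivalence relation and one for the factor. Both need some preparation. All sets and maps are Borel, and null sets are discarded without comment. We use freely that the countable sections of a Borel set can be enumerated in a Borel way.

For an action $X$, let $X^\infty=X\times\N$, with the product of $\mu$ and counting measure, still denoted by $\mu$. The {\it class} of $(x,n)$ is $[x]=Gx\times\N$. The von Neumann algebra of this equivalence relation is $M_X^\infty=M_X\,\overline\otimes\,B(\ell^2)$. A {\it stable equivalence} $\phi:X^\infty\to X'^\infty$ is an isomorphism that maps classes onto classes and multiplies the measure by a constant $\md\phi$. We call it a {\it symmetry} of $X$ if $X'=X$. Then $I(G)$ is the set of moduli of stable equivalences between ergodic actions, and $\cF(\cR_X)$ is the set of moduli of symmetries.

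An {\it extension} of $X$ is an action with an equivariant measure preserving map onto $X$. By freeness, this map is bijective on classes. If a probability space $Y_\cC$ is attached measurably to each class $\cC$, we obtain the extension
$$
\{(x,y):x\in X,\ y\in Y_{[x]}\},\qquad g(x,y)=(gx,y).
$$
Any transformation that moves points within their classes lifts by the same formula. A symmetry $\phi$ lifts, with the same modulus, whenever it induces isomorphisms $Y_\cC\to Y_{\phi\cC}$. The choice $Y_\cC=\{\pm1\}^\cC$, with the uniform product measure, gives the {\it Bernoulli extension}. It is the diagonal action on $X\times\{\pm1\}^{G\times\N}$, and every symmetry lifts to it.

We first turn stable equivalences between different actions into symmetries of a single action.

\begin{lem}\label{lem-bf}
For every countable set $H\subset I(G)$ there is an ergodic action $X$ with $H\subset\cF(\cR_X)$. In particular, $I(G)$ is a group.
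\end{lem}

\begin{proof}
We use two facts.

(a) Two ergodic extensions of an action have an ergodic joining over it, namely almost any ergodic component of their relatively independent joining. Likewise, countably many ergodic actions have a common ergodic extension.

(b) Let $\phi:X^\infty\to X'^\infty$ be a stable equivalence and $Y\to X$ an ergodic extension. Then there are an ergodic extension $Y'\to X'$ and a stable equivalence $Y^\infty\to Y'^\infty$ covering $\phi$, with the same modulus. Indeed, the composite $Y^\infty\to X^\infty\to X'^\infty$ is bijective on classes. Let $Y'$ be the preimage of $X'\times\{1\}$, with its measure multiplied by $\md\phi$. Lift along classes the action of $G$ and the maps $(x',1)\mapsto(x',n)$.

For each $h\in H$ choose a stable equivalence $\phi_h:X_h^\infty\to X_h'^\infty$ of modulus $h$ between ergodic actions. Let $Z_0$ be a common ergodic extension of all $X_h$ and $X_h'$. Suppose $Z_k$ has been constructed, with all current $X_h,X_h'$ as factors, and fix $h$. By (b), $\phi_h$ is covered by a stable equivalence $Z_k^\infty\to Z'^\infty$, where $Z'$ extends $X_h'$. Let $Z_{k+1}$ be an ergodic joining of $Z_k$ and $Z'$ over $X_h'$. Replace $X_h$, $X_h'$ and $\phi_h$ by $Z_k$, $Z'$ and the new equivalence. This enlarges both factors and makes the first equal to $Z_k$. The same step applied to $\phi_h^{-1}$ makes the second equal to $Z_k$.

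Perform each of these two steps infinitely often for each $h$, and let $X$ be the inverse limit of the $Z_k$. It is ergodic. For each $h$, both increasing sequences of factors generate $X$. So the successive maps $\phi_h$ define an isomorphism of $X^\infty$ of modulus $h$. By freeness, the element of $G\times\N$ that relates the images of two points of a class is the same at every stage. Hence the limit and its inverse preserve classes.
\end{proof}

Let $\Lambda<SL(2,\Z)$ be the free group generated by
$$
a=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\2&1\end{pmatrix}.
$$
It acts essentially freely on $\T^2$ with Haar measure. Let $\Gamma=\Z^2\rtimes\Lambda$, where $\Z^2$ is the dual of $\T^2$. The pair $(\Gamma,\Z^2)$ has relative property (T) \cite{Bur}, which we use in the following standard form.

\begin{lem}\label{lem-T}
There are a finite set $S\subset\Gamma$ containing the identity and a constant $\kappa>0$ with the following property. Let $(N,\Tr)$ be a semifinite von Neumann algebra, let $p_1,p_2\in N$ be nonzero projections of finite trace, and let $\pi_i:\Gamma\to\mathcal U(p_iNp_i)$ be homomorphisms with
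\begin{equation}\label{eq-close}
\|\pi_1(\gamma)-\pi_2(\gamma)\|_2\leq\kappa\|p_1\|_2\qquad(\gamma\in S).
\end{equation}
Then there is a nonzero partial isometry $y\in p_1Np_2$ such that $\pi_1(k)y=y\pi_2(k)$ for all $k\in\Z^2$.
\end{lem}

\begin{proof}
Let $\Gamma$ act on $p_1L^2(N)p_2$ by $\eta\mapsto\pi_1(\gamma)\eta\pi_2(\gamma)^*$. The vector $p_1p_2$ has norm at least $(1-\kappa)\|p_1\|_2$, and each $\gamma\in S$ moves it by at most $2\kappa\|p_1\|_2$. For suitable $S$ and $\kappa$ there is therefore a nonzero $\Z^2$-invariant vector. Take its polar part.
\end{proof}

\begin{defi}
Let $X$ be an action. A set $L\subset X\times\T^2$ with countable sections $L_x$ carries the measure $m(E)=\int|E_x|\,d\mu(x)$. We call $L$ a {\it label set} over $X$ if
\begin{enumerate}[label=(\roman*)]
\item $L_{gx}=L_x=\lambda L_x$ for all $g\in G$ and $\lambda\in\Lambda$, and
\item $m(L\cap(X\times E))=0$ for every Haar null set $E\subset\T^2$.
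\end{enumerate}
The groups $G$ and $\Lambda$ act on $L$ through the two coordinates and preserve $m$. We say that $L$ is {\it ergodic} if $G\times\Lambda$ acts ergodically on it. If $G$ has a fundamental domain in $L$, its measure is the {\it covolume} of $L$.
\end{defi}

Label sets pull back to extensions, and we keep the same letter for the pullback. An invariant subset of a label set of finite covolume is again one.

Let $L$ have finite covolume. Enumerating the sections of a fundamental domain gives a {\it chart}: a set $U\subset X^\infty$ and a map $f:U\to\T^2$ that sends $[x]\cap U$ bijectively onto $L_x$. For any chart, $\mu(U)$ is the covolume. The rule $f(\lambda s)=\lambda f(s)$ defines a free action of $\Lambda$ on $U$ within classes, and it is ergodic exactly when $L$ is. Together with the functions $1_Ue^{2\pi ik\cdot f}$, $k\in\Z^2$, this action defines a homomorphism
$$
\pi_L:\Gamma\to\mathcal U(1_UM_X^\infty1_U).
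$$
Since $L_x$ depends only on the class of $x$, a symmetry $\phi$ carries $L$ to a label set $\phi L$ with chart $(\phi U,f\circ\phi^{-1})$. {\it This multiplies the covolume by $\md\phi$.}

\begin{lem}\label{lem-count}
Let $X$ be an action.
\begin{enumerate}[label=(\roman*)]
\item Let $L^1,L^2$ be non-null label sets of finite covolume. If $\pi_{L^1}$ and $\pi_{L^2}$ satisfy (\ref{eq-close}) for some charts, then $L^1\cap L^2$ is non-null.
\item There are countably many label sets of finite covolume whose union contains every label set of finite covolume, up to a null set.
\end{enumerate}
\end{lem}

\begin{proof}
(i) View the operator $y$ of Lemma \ref{lem-T} as a nonzero square integrable function of pairs $(s,s')\in U_1\times U_2$ lying in the same class. The intertwining relation says that $f_1(s)=f_2(s')$ wherever $y(s,s')\neq0$.

(ii) Consider a family of pairwise disjoint non-null label sets of finite covolume. If it were uncountable, then uncountably many members would have covolume at least $1/n$, for some $n$. Since $L^2(M_X^\infty)$ is separable, two of them would satisfy (\ref{eq-close}), contrary to (i). So a maximal such family is countable, and it has the required property by maximality.
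\end{proof}

The next lemma will keep $\Lambda$ ergodic in the extensions that we build.

\begin{lem}\label{lem-erg}
Suppose $\Lambda$ acts freely and ergodically on $X$ within $G$-orbits. Consider an extension with fibres $Y_\cC$. Assume that $L^2(Y_\cC)\ominus\mathbb C$ has an orthonormal basis, determined by $\cC$ up to signs, which is indexed by some finite nonempty subsets of a set $\cJ_\cC$. Assume also that $\cJ_\cC$ is a countable disjoint union of sets $(\cC\cap U)/\Sigma$, where each $\Sigma$ is an amenable group acting freely within classes on a set $U\subset X^\infty$. Then $\Lambda$ acts ergodically on the extension.
\end{lem}

\begin{proof}
Let $\xi$ be an invariant square integrable function, with fibrewise coefficients $\xi(x,F)$ in the given basis. Then
$$
(x,j)\mapsto\sum_{F\ni j}\frac{|\xi(x,F)|^2}{|F|}
$$
is integrable for $\mu$ times counting measure, and invariant under $(x,j)\mapsto(\lambda x,j)$. If it vanishes, then $\xi$ is a function on $X$ and hence is constant.

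Otherwise, for some $U$ and $\Sigma$, there is an invariant set $E$ of pairs $(x,j)$, $j\in([x]\cap U)/\Sigma$, of finite positive measure. Put
$$
\widehat E=\{(x,s):s\in[x]\cap U,\ (x,\Sigma s)\in E\}.
$$
The groups $\Lambda$ and $\Sigma$ act freely on the two coordinates of $\widehat E$, commute, and preserve its measure. Each has a fundamental domain, because its orbits lie in the countable fibres of a coordinate projection. So $L^2(\widehat E)$ is a multiple of the regular representation of $\Lambda$. A fundamental domain $D$ for $\Sigma$ has finite measure. If $\Phi_n\subset\Sigma$ is a right F{\o}lner sequence, the normalized indicator functions of $\Phi_nD$ are almost $\Lambda$-invariant. This contradicts the nonamenability of $\Lambda$.
\end{proof}

Nonamenability of $G$ enters only through the following result. For Bernoulli shifts of groups it is due to Gaboriau and Lyons \cite{GL}.

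\begin{lem}[{\cite[Theorem A]{BHI}}]\label{lem-BHI}
If $G$ is nonamenable and $X$ is an ergodic action, then the orbit equivalence relation of the Bernoulli extension of $X$ contains the orbits of a free ergodic action of the free group on two generators.
\end{lem}

The next construction is Epstein's co-induction \cite{Ep}, carried out for a whole family of subrelations at once.

\begin{lem}\label{lem-base}
Let $G$ be nonamenable, let $X_0$ be an ergodic action, and let $H\subset\cF(\cR_{X_0})$ be a countable group. Then there are an ergodic extension $X$ of $X_0$, a countable group $\Omega$ acting by symmetries of $X$, and an ergodic label set $L^0$ over $X$ such that
\begin{enumerate}[label=(\roman*)]
\item $\md(\Omega)=H$;
\item $L^0$ has a chart of the form $(X\times\{1\},f)$;
\item the sets $\phi L^0$, $\phi\in\Omega$, are pairwise disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
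Choose a symmetry of modulus $h$ for each $h\in H$, and lift it to the Bernoulli extension $X_1$ of $X_0$. This defines an action of the free group $\Omega$ on the set $H$ by symmetries of $X_1$. By Lemma \ref{lem-BHI}, $\Lambda$ acts freely and ergodically on $U=X_1\times\{1\}$ within classes. For a class $\cC$ put
$$
\cO_\cC=\{(\phi,s):\phi\in\Omega,\ s\in\cC\cap\phi U\},\qquad\lambda(\phi,s)=(\phi,\phi\lambda\phi^{-1}s).
$$
This is a free $\Lambda$-set. Let $Y_\cC$ be the compact group of $\Lambda$-equivariant maps $y:\cO_\cC\to\T^2$, with Haar measure. It is a product of copies of $\T^2$, one for each $\Lambda$-orbit. Let $X$ be the resulting extension of $X_1$.

Each $\psi\in\Omega$ induces an equivariant bijection $(\phi,s)\mapsto(\psi\phi,\psi s)$ from $\cO_\cC$ onto $\cO_{\psi\cC}$. So the action of $\Omega$ lifts to $X$. Each value $y(\phi,s)$ is Haar distributed, and almost every $y$ is injective. Hence
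$$
L^0_{(x,y)}=\{y(1,s):s\in[x]\cap U\}
$$
defines a label set, with chart $f(x,y)=y(1,(x,1))$. The section of $\phi L^0$ at $(x,y)$ consists of the values $y(\phi,s)$, $s\in[x]\cap\phi U$, which gives (iii).

The nontrivial characters of $Y_\cC$ are indexed by certain finite nonempty subsets of $(\cO_\cC\times(\Z^2\setminus\{0\}))/\Lambda$. This set is a countable disjoint union of sets $(\cC\cap\phi U)/\Lambda_k$, where $\Lambda_k$ is the stabilizer of a nonzero $k\in\Z^2$ and is therefore cyclic. By Lemma \ref{lem-erg}, $\Lambda$ is ergodic on $X$. So $L^0$ is ergodic, and so is the action of $G$.
\end{proof}

Fix $X$, $\Omega$ and $L^0$ as in Lemma \ref{lem-base}, and put $L^*=\bigcup_{\phi\in\Omega}\phi L^0$. Let $W$ be the Polish group of functions $w:\T^2\to\{\pm1\}$ modulo Haar null sets, with convergence in measure. For $w\in W$, let $Z_w$ be the extension of $X$ whose fibre over $\cC=[x]$ consists of the pairs $(\epsilon,\beta)$ with $\beta\in\{\pm1\}^\cC$ and
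$$
\epsilon:L^*_x\to\{\pm1\},\qquad\epsilon(av)=w(v)\epsilon(v).
$$
Such an $\epsilon$ is determined by a free choice of one sign on each $a$-orbit in $L^*_x$. We let all these signs, and the coordinates of $\beta$, be independent and uniform.

Since $\Omega$ preserves $L^*$, it lifts to $Z_w$. Lemma \ref{lem-erg} applies to the Walsh basis of the fibres, with
$$
\cJ_\cC=\cC\sqcup\bigsqcup_{\phi\in\Omega}\big(\cC\cap\phi(X\times\{1\})\big)/\langle a\rangle .
$$
So $Z_w$ is ergodic, and $L^0$ remains ergodic over $Z_w$. The same is then true of each $\phi L^0$.

Choose Borel representatives of the $a$-orbits in $L_x^*$. This identifies $Z_w$ with a measure space $X\times\{\pm1\}^J$ that does not depend on $w$, where $J$ is countable. In these coordinates
\begin{equation}\label{eq-action}
g(x,\omega)=(gx,\omega'),\qquad\omega'_j=\omega_{\gamma(j)}\prod_{u\in F_j}w(u).
\end{equation}
Here the permutation $\gamma$ of $J$ and the finite sets $F_j\subset L^*_x$ depend on $g$ and $x$, but not on $w$.

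The next lemma says that the signs create no new label sets.

\begin{lem}\label{lem-atom}
Let $w\in W$, and let $K$ be a non-null label set of finite covolume over $Z_w$. Then there is a label set $L$ of finite covolume over $X$ such that $K\cap L$ is non-null.
\end{lem}

\begin{proof}
Let $q(x,v)$ be the probability, over $\omega$, that $v\in K_{(x,\omega)}$. This function is invariant under $G\times\Lambda$. Write $K$ as a union of graphs of partial functions $h_n$ on $Z_w$. Then $q(x,v)>0$ exactly when $v$ is an atom of the law of some $h_n(x,\cdot)$. So $\{q>0\}$ has countable sections. We first show that it is non-null.

For $0<\rho<1$, let $Z^\rho$ be the space of triples $(x,\omega,\omega')$ in which the pairs $(\omega_j,\omega_j')$ are independent, with uniform marginals and correlation $\rho$. By (\ref{eq-action}), the diagonal action of $G$ preserves this measure. The two projections onto $Z_w$ give two pullbacks $K^1,K^2$ of $K$ and two trace preserving embeddings $\iota_1,\iota_2$ of $M_{Z_w}^\infty$ into $M_{Z^\rho}^\infty$. The noise operator $T_\rho$ multiplies a Walsh function of degree $d$ by $\rho^d$, and it tends strongly to the identity as $\rho\to1$. Hence $\|\iota_1(y)-\iota_2(y)\|_2\to0$ for every square integrable $y$. For $\rho$ close to $1$, the homomorphisms $\pi_{K^i}=\iota_i\circ\pi_K$ therefore satisfy (\ref{eq-close}). By Lemma \ref{lem-count}(i), $K^1\cap K^2$ is non-null. So for some $n,n'$ and a non-null set of $x$,
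\begin{equation}\label{eq-coincide}
\mathbb P\big(h_n(x,\omega)=h_{n'}(x,\omega')\big)>0 .
\end{equation}

The Bonami--Beckner inequality $\|T_{\sqrt\rho}\,\xi\|_2\leq\|\xi\|_{1+\rho}$ \cite{Bon,Bec} gives
$$
\mathbb P(\omega\in E,\ \omega'\in E')\leq\big(\mathbb P(E)\,\mathbb P(E')\big)^{1/2+\vartheta},\qquad\vartheta=\frac1{1+\rho}-\frac12>0 .
$$
Suppose the law of $h_n(x,\cdot)$ has no atoms. Given $\delta>0$, partition $\T^2$ into finitely many sets of mass at most $\delta$ for this law. Apply the last inequality to their preimages under $h_n(x,\cdot)$ and $h_{n'}(x,\cdot)$, and sum using the Cauchy--Schwarz inequality. This bounds the probability in (\ref{eq-coincide}) by $\delta^\vartheta$, so it is zero. Hence the law has an atom whenever (\ref{eq-coincide}) holds, and $\{q>0\}$ is non-null.

Choose $c>0$ such that $L=\{q>c\}$ is non-null. For every $E\subset L$, the part of $K$ lying over $E$ has measure $\int_Eq\,dm$. It follows that $L$ is a label set and that $K\cap L$ is non-null.

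Finally, let $D_K$ be a fundamental domain for $K$, and let $p(x,v)$ be the probability that $((x,\omega),v)\in D_K$. Then
$$
\sum_{g\in G}p(gx,v)=q(x,v)\in(c,1]\quad\text{on }L,\qquad\int_Lp\,dm\leq m(D_K).
$$
On each $G$-orbit in $L$, the function $p$ attains its maximum on a finite set. Choosing one such point gives a fundamental domain $D$, and $c\,m(D)\leq\int_Dq\,dm=\int_Lp\,dm<\infty$.
\end{proof}

\begin{defi}
A {\it marking} of a label set $K$ over $Z_w$ is a bounded $G$-invariant function $\xi$ on $K$ such that $\xi(z,av)=w(v)\xi(z,v)$.
\end{defi}

By construction, $\xi((x,\epsilon,\beta),v)=\epsilon(v)$ is a nowhere vanishing marking of $L^*$. For generic $w$, the other label sets over $X$ have no markings.

\begin{lem}\label{lem-generic}
Let $L$ be a label set of finite covolume over $X$, disjoint from $L^*$. Then for a comeager set of $w\in W$, the pullback of $L$ to $Z_w$ has no nonzero marking.
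\end{lem}

\begin{proof}
Let $D\subset L$ be a fundamental domain. The bounded $G$-invariant functions on the pullback are determined by their restrictions to $D\times\{\pm1\}^J$. So the formula
$$
(V_w\xi)(z,v)=w(v)\,\xi(z,av)
$$
defines a unitary $V_w$ on the fixed Hilbert space $L^2(D\times\{\pm1\}^J)$. Markings are fixed vectors of $V_w$.

Fix $\xi=h\cdot\prod_{j\in F}\omega_j$, where $h\in L^\infty(D)$ and $F\subset J$ is finite, possibly empty. Put $c=\|h\|_\infty^2\,m(D)$. For $k\geq0$ and $d=(x,v)\in D$, let $g\in G$ be the element with $(gx,a^kv)\in D$. Then
$$
(V_w^k\xi)(x,\omega,v)=w(v)w(av)\cdots w(a^{k-1}v)\,h(gx,a^kv)\prod_{j\in F}\omega_j',
$$
with $\omega'$ as in (\ref{eq-action}). Integrating over $\omega$, and cancelling repeated factors using $w^2=1$, we obtain
\begin{equation}\label{eq-corr}
\langle V_w^k\xi,\xi\rangle=\int_Dr_k(d)\prod_{u\in S_k(d)}w(u)\,dm(d).
\end{equation}
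Here the function $r_k$ and the finite sets $S_k(d)\subset L_x\cup L_x^*$ do not depend on $w$, and $|r_k|\leq\|h\|_\infty^2$. The points $v,av,\dots,a^{k-1}v$ are distinct, and they do not belong to $L^*_x$. So none of them is cancelled, and
$$
|S_k(d)|\geq k .
$$
By condition (ii) in the definition of a label set and dominated convergence, (\ref{eq-corr}) is continuous in $w$. Hence so is
$$
A_n(w)=\Big\|\frac1n\sum_{k=0}^{n-1}V_w^k\xi\Big\|^2 .
$$

We claim that for each $\varepsilon>0$ the open set $\{w:\inf_nA_n(w)<\varepsilon\}$ is dense. Fix $w$, $n$ and $0<\delta<1/2$. Divide $\T^2$ into a grid of squares. Let $\eta\in W$ be a random function that is constant on each square and equals $-1$ there with probability $\delta$, independently for different squares. Once the grid separates the points of $S_k(d)$, the expectation of $\prod_{u\in S_k(d)}\eta(u)$ is $(1-2\delta)^{|S_k(d)|}$. So, as the mesh tends to zero, dominated convergence gives
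$$
\limsup\big|\mathbb E\langle V_{w\eta}^k\xi,\xi\rangle\big|\leq c(1-2\delta)^k,
$$
and therefore
$$
\limsup\mathbb E\,A_n(w\eta)\leq\frac c{n^2}\sum_{k,l=0}^{n-1}(1-2\delta)^{|k-l|}\leq\frac c{n\delta}.
$$
The expected Haar measure of $\{\eta=-1\}$ is $\delta$. By Markov's inequality, for a fine grid there is a realization of $\eta$ for which this set has measure at most $3\delta$ and $A_n(w\eta)\leq6c/(n\delta)$. Taking first $\delta$ small and then $n$ large proves the claim.

Thus $\inf_nA_n(w)=0$ for a comeager set of $w$, and for such $w$ the vector $\xi$ is orthogonal to every fixed vector of $V_w$. Countably many vectors $\xi$ of the above form span a dense subspace, and the lemma follows.
\end{proof}

We can now compute the fundamental group of the equivalence relation.

\begin{theo}\label{thm-rel}
For a comeager set of $w\in W$ we have $\cF(\cR_{Z_w})=H$.
\end{theo}

\begin{proof}
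Since $\Omega$ lifts to $Z_w$, we have $H\subset\cF(\cR_{Z_w})$ for every $w$. Apply Lemma \ref{lem-count}(ii) to $X$, and remove $L^*$ from each of the resulting label sets. This gives label sets $L^1,L^2,\dots$ that do not depend on $w$. Choose $w$ in the comeager set where the conclusion of Lemma \ref{lem-generic} holds for all of them.

Let $\psi$ be any symmetry of $Z_w$, and put $K=\psi L^0$. This is an ergodic label set of covolume $\md\psi$. A marking depends only on the label and on the class of $z$, so $\psi$ transports the marking of $L^0$ to a nowhere vanishing marking $\xi$ of $K$.

Suppose that $K\setminus L^*$ is non-null. By Lemma \ref{lem-atom} it meets the pullback of some label set of finite covolume over $X$, and hence some $L^n$, in a non-null set. The function equal to $\xi$ on $K\cap L^n$ and to zero on $L^n\setminus K$ is then a nonzero marking of $L^n$. This contradicts the choice of $w$.

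Therefore $K\subset L^*$, and $K$ meets some $\phi L^0$, $\phi\in\Omega$, in a non-null set. Both label sets are ergodic, so they are equal. Comparing covolumes gives $\md\psi=\md\phi\in H$.
\end{proof}

To pass to the factor we need Popa's conjugacy criterion for Cartan subalgebras. The following form combines \cite[Theorem A.1]{Po06a} with \cite[Theorem 2.1 and Corollary 2.3]{Po06b}; see also \cite[Section 2]{PVb}.

\begin{lem}\label{lem-Popa}
Let $M=A\rtimes G$ be the crossed product of an ergodic action, and let $p\in A$ be a nonzero projection. Let $B\subset pMp$ be an abelian von Neumann subalgebra such that $C=B'\cap pMp$ is a Cartan subalgebra of $pMp$. Then either $C$ is unitarily conjugate to $Ap$ in $pMp$, or there are unitaries $b_n\in B$ with $\|E_A(b_nu_g^*)\|_2\to0$ for every $g\in G$.
\end{lem}

\begin{theo}\label{thm-factor}
Let $Y$ be an action that carries a label set with a chart of the form $(Y\times\{1\},f)$. Let $Z$ be its Bernoulli extension, and suppose $Z$ is ergodic. Then $\cF(M_Z)=\cF(\cR_Z)$.
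\end{theo}

\begin{proof}
Write $M=M_Z$ and $A=L^\infty(Z)$. The chart gives a homomorphism $\pi:\Gamma\to\mathcal U(M)$. Since $f$ is injective on orbits, $\pi(\Z^2)'\cap M=A$. Let $\alpha:M\to pMp$ be an isomorphism, where we may assume $p\in A$. Put
$$
B=\alpha(\pi(\Z^2))'',\qquad C=\alpha(A)=B'\cap pMp .
$$
If $C$ is unitarily conjugate to $Ap$, then $\tau(p)\in\cF(\cR_Z)$ by \cite{FM}, which is what we need. Otherwise Lemma \ref{lem-Popa} gives unitaries $b_n\in B$ whose Fourier coefficients tend to zero. We derive a contradiction.

Points of $Z$ are pairs $(y,\beta)$ with $\beta\in\{\pm1\}^{G\times\N}$. Let $\zeta\in\{\pm1\}^{G\times\N}$ have independent coordinates, each equal to $-1$ with probability $\delta\in(0,1/2)$. Let $Q$ be the algebra of bounded functions of $\zeta$, and put
$$
N=(A\,\overline\otimes\,Q)\rtimes G\supset M .
$$
The map $(y,\beta,\zeta)\mapsto(y,\beta\zeta,\zeta)$ is measure preserving and equivariant. It defines an automorphism $\theta$ of $N$ fixing every $u_g$. For each $x\in M$ we have $\|\theta(x)-x\|_2\to0$ as $\delta\to0$. Apply Lemma \ref{lem-T} to $\alpha\pi$ and $\theta\alpha\pi$. For small $\delta$, which we now fix, it gives a nonzero partial isometry $v\in pN\theta(p)$ with
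\begin{equation}\label{eq-v}
xv=v\theta(x)\qquad(x\in B).
\end{equation}

We claim that
\begin{equation}\label{eq-control}
\text{if $x\in pN$ and $b_nx=xc_n$ with contractions $c_n\in M$, then $x\in M$.}
\end{equation}
For $d,d'\in Q$ of mean zero,
$$
E_M(d^*b_nd')=\sum_{g\in G}\tau(d^*u_gd'u_g^*)\,E_A(b_nu_g^*)\,u_g .
$$
This tends to zero in $\|\cdot\|_2$, because the shift on $\zeta$ is mixing. By approximation, $\|E_M(x_0^*b_nx_0)\|_2\to0$ whenever $x_0\in N$ and $E_M(x_0)=0$. For $x$ as in (\ref{eq-control}), the element $x_0=x-E_M(x)$ satisfies $b_nx_0=x_0c_n$. Thus
$$
\|x_0\|_2^2=\|b_nx_0\|_2^2=\tau(c_n^*x_0^*b_nx_0)\leq\|E_M(x_0^*b_nx_0)\|_2\to0,
$$
which proves the claim.

By (\ref{eq-control}), $B'\cap pNp=C$. Together with (\ref{eq-v}), this gives $v\theta(C)v^*\subset C$ and $v^*v=\theta(e)$ for a nonzero projection $e\in C$. Let $u\in pMp$ be a unitary normalizing $C$. Since $\theta(u^*b_nu)\in\theta(C)$ commutes with $v^*v$, we have
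$$
b_n\cdot v\theta(u)v^*=v\theta(u)v^*\cdot v\theta(u^*b_nu)v^* .
$$
The last factor is a contraction in $C$, so $v\theta(u)v^*\in M$ by (\ref{eq-control}). Such unitaries $u$ span a weakly dense subspace of $pMp$. Hence
\begin{equation}\label{eq-inside}
v\theta(pMp)v^*\subset M .
\end{equation}

Let $a_n=\prod_{k\leq n}\beta_{1,k}\in A$ and $d_n=\prod_{k\leq n}\zeta_{1,k}\in Q$, where $1$ is the identity of $G$. Then $\theta(a_n)=a_nd_n$, and $d_n\to0$ weakly. For $c,c'\in M$ and $d,d'\in Q$,
$$
E_M(cd\,\theta(a_n)\,d'c')=\tau(dd_nd')\,ca_nc' .
$$
By approximation, $\|E_M(x\theta(a_n)x')\|_2\to0$ for all $x,x'\in N$. Choose a partial isometry $s\in M$ with $ss^*=e$ and $s^*s\in A$, and put $x_n=v\theta(sa_ns^*)v^*$. Then $\|x_n\|_2=\|e\|_2>0$ and $\|E_M(x_n)\|_2\to0$. But $x_n\in M$ by (\ref{eq-inside}). This is the desired contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-main}.}
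The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) are immediate. Assume (i). By Lemma \ref{lem-bf} there is an ergodic action $X_0$ with $H\subset\cF(\cR_{X_0})$. Construct $X$ by Lemma \ref{lem-base}. By Theorem \ref{thm-rel}, there is $w$ with $\cF(\cR_{Z_w})=H$. The ergodic action $Z_w$ is the Bernoulli extension of the action $Y$ obtained by forgetting $\beta$, and the pullback of $L^0$ to $Y$ has a chart of the form $(Y\times\{1\},f)$. So $\cF(M_{Z_w})=H$ by Theorem \ref{thm-factor}. \qed

\medskip
Corollary \ref{coro-PV} is the case $H=\{1\}$.

\medskip
\noindent{\bf Proof of Corollary \ref{coro-T}.}
The group $G$ is ICC and has property (T). So $\cF(M_X)$ and $\cF(\cR_X)$ are countable for every ergodic action \cite{GG,Po86}; see \cite[Section 1]{PVb}. By Theorem \ref{thm-main}, it remains to show that $I(G)=\R_+$.

Let $s>0$ be irrational, and consider the affine action of $(\Z^n+s\Z^n)\rtimes SL(n,\Z)$ on $\R^n$. It is essentially free and ergodic, and it preserves Lebesgue measure. The restriction of its orbit relation to $[0,1)^n$ comes from a free ergodic action of $s\Z^n\rtimes SL(n,\Z)\cong G$ on $\R^n/\Z^n$. The restriction to $[0,s)^n$ comes from a free ergodic action of $G$ on $\R^n/s\Z^n$. Hence $s^n\in I(G)$. These numbers generate $\R_+$, and $I(G)$ is a group by Lemma \ref{lem-bf}. \qed

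\medskip
\noindent{\bf A Final Remark:}
The proof gives more than existence. If $G$ is nonamenable, $X_0$ is any ergodic action, and $H$ is any countable subgroup of $\cF(\cR_{X_0})$, then $H$ is realized by an extension of $X_0$. By Lemma \ref{lem-dual}, the frame representations of that extension which have duals are exactly those whose dimension lies in $H$.

Three questions are not settled here. We do not determine the uncountable fundamental groups arising from a given $G$. We do not decide whether $\cF(M_X)\subset I(G)$ for every ergodic action. Finally, our actions depend on a generic function of the labels and are not given as algebraic actions, so the theorem does not compute $\cF(L(G))$ for any new group.

\end{document}
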